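\documentclass{amsart}
\usepackage{amssymb,latexsym}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tB}{\widetilde B}
\newcommand{\tPhi}{\widetilde\Phi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dep}{dp}

\begin{document}

\title[Dyer's conjecture on reflection orderings]
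{Mixed reflection functors and\\ Dyer's conjecture on reflection orderings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}
\label{sec:intro}

We prove that, in an arbitrary Coxeter group, every biclosed set of
positive roots is an initial section of a reflection ordering. More
precisely, reflection orderings correspond bijectively to maximal chains
of biclosed sets. This was conjectured by Dyer~\cite{Dy93,Dy19}.
Outside finite and affine type, the strongest earlier result is the
recent solution in rank three~\cite{rank3}.

The method has some resemblance to that of Brenti, Fomin, and
Postnikov~\cite{BFP}. They attach to each root an operator with two
parameters $p$ and~$q$, check the Yang-Baxter equations one dihedral
subgroup at a time, and obtain order-theoretic information by rescaling
and passing to a limit. We also rescale and pass to a limit, with linear maps in
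place of the scalars $p$ and~$q$, and with functors in place of
operators.

The paper is organized as follows.
Section~\ref{sec:prelim} contains the background on root systems, the
statement and history of the main theorem, and a test for biclosedness.
In Section~\ref{sec:functors}, we unfold the Coxeter diagram into a
graph and define the \emph{mixed reflection functors}. They act on
collections of linear maps subject to the relations
\[
q_i\,p_i=\lambda_i\,,
\]
where the scalars $\lambda_i$ come from a linear function on the roots.
This function plays the part of the spectral parameter.

In Section~\ref{sec:rescaling}, we rescale and let the parameter tend to
zero. Different rescalings have different limits. We show that a limit
can always be chosen to suit a given chain of torsion classes.

The main theorem is proved in Section~\ref{sec:proof}, after a look at
the smallest example. In Section~\ref{sec:twisted}, we apply it to
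twisted Bruhat orders, and show that it does not extend to pairs of
biclosed sets which are not nested.

\section{Coxeter groups and biclosed sets}
\label{sec:prelim}

Our general reference is~\cite{BB}. Let $(W,S)$ be a Coxeter system with
Coxeter matrix $m(s,t)$. Let $V$ be the real vector space with basis
$\{\alpha_s\}_{s\in S}$ and symmetric bilinear form
\[
(\alpha_s,\alpha_t)=-2\cos\frac{\pi}{m(s,t)}\,.
\]
The group $W$ acts by $s(v)=v-(v,\alpha_s)\alpha_s$. We write
$\Phi=\Phi^+\sqcup(-\Phi^+)$ for the root system, and $s_\gamma$ for the
reflection in a root~$\gamma$.

The \emph{depth} $\dep(\gamma)$ of a positive root is the least length
of an element of $W$ that makes it negative. The roots of depth~$1$ are
the simple roots, and the depth of any other positive root is lowered by
some $s\in S$. For $\gamma\neq\alpha_s$, the difference
$\dep(\gamma)-\dep(s\gamma)$ equals $1$, $0$, or $-1$, according to the
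sign of $(\gamma,\alpha_s)$; see \cite[Section~4.6]{BB}.
Let $\Phi_d$ be the set of positive roots of depth at most~$d$.

By a \emph{flat} we mean a subspace $P\subseteq V$ of dimension $1$
or~$2$ which is spanned by roots. Let $\Delta(P)$ be the set of roots on
the extreme rays of the cone spanned by $\Phi^+\cap P$. A simple root
that lies in $P$ belongs to $\Delta(P)$. If $\alpha_s\notin P$, then $s$
maps $\Phi^+\cap P$ onto $\Phi^+\cap sP$, so that
\begin{equation}
\label{eq:Delta}
\Delta(sP)=s\Delta(P)\qquad\text{if }\alpha_s\notin P.
\end{equation}
When $\dim P=2$, the set $\Delta(P)=\{a,b\}$ gives the canonical
generators of a maximal dihedral subgroup $W_P=\langle s_a,s_b\rangle$.
We then have $\Phi\cap P=W_P\{a,b\}$, and $-(a,b)$ is either at least~$2$
or equal to $2\cos(\pi/m)$ for an integer $m\geq2$;
see~\cite{Dy90,Dy91}.

\begin{definition}
A root $\gamma$ is \emph{between} two distinct roots if it is a linear
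combination of them with positive coefficients. A set of roots is
\emph{closed} if it contains every root between two of its elements.
A set $B\subseteq\Phi^+$ is \emph{biclosed} if $B$ and
$\Phi^+\setminus B$ are closed.

A \emph{reflection ordering}~\cite{Dy93} is a total order on $\Phi^+$
such that $\alpha<\gamma<\beta$ whenever $\alpha<\beta$ and $\gamma$ is
between $\alpha$ and~$\beta$. Its \emph{initial sections} are its lower
order ideals.
\end{definition}

Initial sections are clearly biclosed. Dyer asked for the converse
in~\cite{Dy93}, and the conjecture is discussed in its stronger form, for
chains, in \cite[Section~2]{Dy19}. For finite $W$ it is classical:
biclosed sets are inversion sets, and reflection orderings come from
reduced decompositions of the longest element. Affine groups are treated
in the work of Barkley and Speyer~\cite{BS1,BS2}. The groups of rank
three were settled by Barkley, Defant, Hersh, McCammond, McConville, and
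Speyer~\cite{rank3}. Our main result has no restriction on the rank or
on the labels $m(s,t)$.

\begin{theorem}
\label{th:main}
Let $(W,S)$ be any Coxeter system.
\smallskip

\noindent\textbf{1.}
For every chain of biclosed sets, there is a reflection ordering which
has all members of the chain among its initial sections. In particular,
every biclosed set is an initial section of a reflection ordering.
\smallskip

\noindent\textbf{2.}
Sending an ordering to the set of its initial sections is a bijection
between reflection orderings and maximal chains of biclosed sets.
\smallskip

\noindent\textbf{3.}
If $B'$ covers $B$ in the inclusion order on biclosed sets, then
$|B'\setminus B|=1$.
\end{theorem}

\begin{remark}
\label{rem:ybe}
Biclosed sets can be seen in the equations of~\cite{BFP}. Let $W$ be a
simply laced Weyl group, and suppose that the parameters of the mixed
Bruhat operators satisfy $p_\gamma=q_\gamma+1$. By
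\cite[Section~5]{BFP}, the Yang-Baxter equations then reduce to
\[
q_\alpha q_\beta=q_{\alpha+\beta}\,(q_\alpha+q_\beta+1)
\qquad(\alpha,\beta,\alpha+\beta\in\Phi^+).
\]
The function equal to $-1$ on $B$ and to $0$ elsewhere is a solution
exactly when $B$ is biclosed. Such solutions arise from the family
of~\cite{BFP} as the parameter goes to infinity along a generic ray, and
$B$ is then cut out by a half-space. In an infinite group, a biclosed
set need not be cut out by a half-space (see Example~\ref{ex:affine}).
This is why we will need more than scalar parameters.
\end{remark}

For any $B\subseteq\Phi^+$, put $H(B)=B\cup-(\Phi^+\setminus B)$. This
set contains exactly one root from each pair $\pm\gamma$. It fails to be
closed exactly when three of its elements satisfy a linear relation with
positive coefficients. Two of the three then have one sign, and the
third has the other sign. It follows that $B$ is biclosed if and only if
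$H(B)$ is closed. Hence the action of $W$ on subsets of $\Phi^+$ defined
by $H(w\cdot B)=wH(B)$ preserves biclosed sets. Explicitly,
\begin{equation}
\label{eq:action}
s\cdot B=
\begin{cases}
s(B\setminus\{\alpha_s\}) & \text{if }\alpha_s\in B,\\
sB\cup\{\alpha_s\} & \text{if }\alpha_s\notin B.
\end{cases}
\end{equation}

\begin{lemma}
\label{lem:test}
Let $B\subseteq\Phi^+$. Suppose that the following holds for every
$w\in W$ and every two-dimensional flat~$P$: if $\Delta(P)$ is contained
in $w\cdot B$ (resp.\ is disjoint from it), then so is $\Phi^+\cap P$.
Then $B$ is biclosed.
\end{lemma}

\begin{proof}
Let $H=H(B)$. We must show that $H\cap P$ is closed for each
two-dimensional flat~$P$. Let $\Delta(P)=\{a,b\}$ and $\kappa=-(a,b)$.
Define roots $r_n$, $n\in\mathbb{Z}$, by
\[
r_0=-b,\qquad r_1=a,\qquad
r_{n+1}=-s_{r_n}(r_{n-1})=\kappa\,r_n-r_{n-1}\,.
\]
Then $\Phi\cap P=\{\pm r_n\}$, and each pair $\{-r_n,r_{n+1}\}$ equals
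$w\{a,b\}$ for some $w\in W_P$.

Suppose that $H$ contains exactly one of $r_n,r_{n+1}$ for some~$n$.
Then $w^{-1}H$ contains both or neither of $a,b$. By hypothesis,
$w^{-1}H\cap P=\pm(\Phi^+\cap P)$, so $H\cap P$ is closed.

Otherwise $H\cap P$ is $\{r_n\}$ or $\{-r_n\}$. In this case
$\kappa\geq2$, since $\kappa=2\cos(\pi/m)$ would give $r_m=-r_0$. The
recurrence now shows that $(r_0,r_n)\geq2$ for all~$n$. Thus $H\cap P$
is cut out of $\Phi\cap P$ by an open half-plane, and is again closed.
\end{proof}

\section{Mixed reflection functors}
\label{sec:functors}

From now until the last step of the proof of Theorem~\ref{th:main}, the
set $S$ is finite. We first replace the Coxeter diagram by a graph. This
kind of unfolding goes back to Lusztig~\cite{Lu}.

Let $E$ be the set of pairs $\{s,t\}$ with $3\leq m(s,t)<\infty$, and let
\[
Y=\prod_{\{s,t\}\in E}\{1,\dots,m(s,t)-1\}\,.
\]
The vertex set of our graph is $I=S\times Y$, divided into the blocks
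$I_s=\{s\}\times Y$. For $\{s,t\}\in E$, join $(s,y)$ to $(t,y')$ by an
edge if $y$ and $y'$ differ by $\pm1$ in the coordinate $\{s,t\}$ and
agree elsewhere. For $m(s,t)=\infty$, join $(s,y)$ to $(t,y)$ by two
edges. There are no other edges; in particular, there are none inside a
block. Let $n_{ij}$ be the number of edges between $i$ and~$j$.

To the vertex $i=(s,y)$ we assign the positive number
\[
v_i=\prod_{\{t,u\}\in E}\sin\frac{\pi y_{tu}}{m(t,u)}\,.
\]
The addition formula for the sine gives
\begin{equation}
\label{eq:eigen}
\sum_{i\in I_s}n_{ij}v_i=-(\alpha_s,\alpha_t)\,v_j
\qquad(j\in I_t,\ t\neq s).
\end{equation}
Equip $\mathbb{Z}^I$ with the form $(e_i,e_j)=2\delta_{ij}-n_{ij}$, and
define isometric involutions $\sigma_s$ and a linear map
$\rho:\mathbb{Z}^I\to V$ by
\[
\sigma_s(c)=c-\sum_{i\in I_s}(c,e_i)\,e_i\,,\qquad
\rho(e_i)=v_i\,\alpha_s\quad(i\in I_s).
\]
Equation \eqref{eq:eigen} says that $\rho\,\sigma_s=s\rho$.

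Let $\tPhi$ be the orbit of the set $\{e_i\}$ under the group generated
by the~$\sigma_s$. For $c\in\tPhi$, the vector $\rho(c)$ is a positive
multiple of a unique root~$\gamma$; we say that $c$ lies
\emph{over}~$\gamma$. The map $\sigma_s$ is a bijection from the vectors
over $\gamma$ to those over~$s\gamma$. Let $\tPhi^+$ be the set of
vectors over positive roots.

The elements of $\tPhi$ are real roots for the generalized Cartan matrix
$(2\delta_{ij}-n_{ij})$. Hence each has all of its coordinates of one
sign~\cite{Kac}, and satisfies $(c,c)=2$. Two consequences will be used.
The vectors over $\alpha_s$ are exactly the $e_i$ with $i\in I_s$.
And no element of $\tPhi$ is divisible in $\mathbb{Z}^I$ by an integer
greater than~$1$.

We next choose the scalars. Let $F\subset\mathbb{R}$ be a number field
containing all $(\alpha_s,\alpha_t)$ and all~$v_i$. Let $K$ be its
completion at a finite prime, with ring of integers~$\cO$,
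uniformizer~$\varpi$, and residue field~$k$. The ring $\cO$ is compact,
and $k$ is finite.

A \emph{parameter} for a flat $P$ is an $F$-linear map $x$ from the
$F$-span of $\Phi$ to~$K$ whose kernel is the $F$-span of $\Phi\cap P$,
and for which all the scalars
\[
\lambda_i=x(\rho(e_i))=v_i\,x(\alpha_s)\qquad(i\in I_s)
\]
lie in $\varpi\cO$. Every flat has a parameter, because $K$ has infinite
dimension over~$F$ and $x$ may be multiplied by a power of~$\varpi$.
If $x$ is a parameter for~$P$, then $sx=x\circ s$ is a parameter
for~$sP$. The $\lambda_i$ with $i\in I_s$ are all zero if
$\alpha_s\in P$, in which case $sx=x$. Otherwise they are all nonzero.

Replace each edge of the graph by two opposite arrows $h$ and~$\bar h$,
and choose signs with $\varepsilon(\bar h)=-\varepsilon(h)$. Let $R$ be
one of the rings $K$, $\cO$,~$k$. Consider free $R$-modules $M_i$
$(i\in I)$ of finite rank, with a linear map $M_h:M_j\to M_i$ for every
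arrow $h:j\to i$. The maps at the vertex $i$ assemble into
\[
M_i\xrightarrow{\ p_i\ }M(i)\xrightarrow{\ q_i\ }M_i\,,
\qquad M(i)=\bigoplus_{h:j\to i}M_j\,,
\]
where $p_i$ has components $M_{\bar h}$ and $q_i$ has components
$\varepsilon(h)M_h$. We call $M$ a \emph{representation} with
parameter~$x$ if
\begin{equation}
\label{eq:relation}
q_i\,p_i=\lambda_i\qquad\text{for all }i\in I.
\end{equation}
These are modules over the deformed preprojective algebra of
Crawley-Boevey and Holland~\cite{CBH}. They form a category
$\Rep_x(R)$. The \emph{dimension} of $M$ is the vector of ranks of
the~$M_i$. Over a field in which $\lambda_i=0$, there is a unique
representation $L_i$ of dimension~$e_i$.

\begin{definition}
Let $s\in S$, and let $\eta\in\{+,-\}^{I_s}$. Suppose that
$M\in\Rep_x(R)$ is such that $q_i$ is surjective whenever $\eta_i=+$,
and $p_i$ is split injective whenever $\eta_i=-$. The \emph{mixed
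reflection functor} $\Sigma_s^\eta$ changes $(M_i,p_i,q_i)$, for each
$i\in I_s$, into
\[
(M_i',p_i',q_i')=
\begin{cases}
(\ker q_i,\ \text{inclusion},\ p_iq_i-\lambda_i)&\text{if }\eta_i=+,\\[.03in]
(\coker p_i,\ p_iq_i-\lambda_i,\ \text{projection})&\text{if }\eta_i=-,
\end{cases}
\]
and leaves the rest of $M$ unchanged. Here $p_iq_i-\lambda_i$ is an
endomorphism of~$M(i)$. By \eqref{eq:relation}, it takes values in
$\ker q_i$ and vanishes on the image of~$p_i$. For constant $\eta$, we
write $\Sigma_s^+$ and~$\Sigma_s^-$.
\end{definition}

At a single vertex, these are the reflection functors of~\cite{CBH} for
$\lambda_i\neq0$, and those used by Baumann and Kamnitzer~\cite{BK} for
$\lambda_i=0$. We need the following properties.

\begin{lemma}
\label{lem:functors}
\textbf{1.}
If $M\in\Rep_x(R)$ has dimension $c$ and $\Sigma_s^\eta M$ is defined,
then $\Sigma_s^\eta M$ lies in $\Rep_{sx}(R)$ and has
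dimension~$\sigma_sc$. The functors $\Sigma_s^\eta$ and
$\Sigma_s^{-\eta}$ are inverse equivalences between their domains. They
preserve short exact sequences with terms in these domains, and commute
with the base changes $\cO\to K$ and $\cO\to k$.
\smallskip

\noindent\textbf{2.}
If $x(\alpha_s)\neq0$, then $\Sigma_s^\eta$ is an equivalence from all
of $\Rep_x(K)$ to $\Rep_{sx}(K)$.
\smallskip

\noindent\textbf{3.}
Let $R$ be a field in which $\lambda_i=0$ for $i\in I_s$. Then $M$ and
$\Sigma_s^\eta M$ have the same composition factors, apart from the
$L_i$ with $i\in I_s$. When $\Sigma_s^+M$ is defined, there is a
morphism $M\to\Sigma_s^+M$ whose kernel and cokernel are direct sums of
such~$L_i$.
\end{lemma}

\begin{proof}
For either sign, we have
\begin{equation}
\label{eq:new}
q_i'p_i'=-\lambda_i\,,\qquad p_i'q_i'=p_iq_i-\lambda_i\,.
\end{equation}
Let $h:j\to i$ be an arrow. The term of $q_jp_j$ that comes from
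$\bar h$ is the negative of the diagonal block of $p_iq_i$ indexed
by~$h$. So for $j\notin I_s$, the scalar $\lambda_j$ is replaced by
$\lambda_j+\sum_{i\in I_s}n_{ij}\lambda_i$. At every vertex~$j$, the new
scalar is therefore $x(\rho\,\sigma_se_j)=(sx)(\rho(e_j))$.

If $\eta_i=+$, then
\[
0\to M_i'\xrightarrow{\ p_i'\ }M(i)\xrightarrow{\ q_i\ }M_i\to0
\]
is split exact. This gives the dimension and the compatibility with base
change. It also identifies $\coker p_i'$ with~$M_i$, and the projection
with~$q_i$. By \eqref{eq:new}, $p_i'q_i'+\lambda_i=p_iq_i$, so the
opposite functor restores $p_i$ as well. The case $\eta_i=-$ is dual.
Exactness follows from the snake lemma. This proves part~1.

If $\lambda_i$ is invertible, then $q_i$ is surjective and $p_i$ is split
injective by~\eqref{eq:relation}. This proves part~2.

For part~3, change one vertex $i$ at a time. If $\eta_i=+$, then
$p_i:M_i\to\ker q_i$ and the identity maps at the other vertices form a
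morphism from the old representation to the new one. Its kernel and
cokernel are supported at~$i$. If $\eta_i=-$, the same holds with old
and new interchanged. Finally, a representation supported on $I_s$ is a
direct sum of the~$L_i$, since $I_s$ contains no edges.
\end{proof}

The next statement is reminiscent of the Yang-Baxter
equations. Start from some $L_i$ and apply reflection functors along a
word, with a nonzero parameter at every step. The outcome depends only
on the final parameter and dimension, and not on the word or on the
signs.

\begin{proposition}
\label{pro:unique}
Let $x$ be a parameter for a flat~$P$, and let $c$ lie over a root
$\gamma\in\Delta(P)$. Up to isomorphism, $\Rep_x(K)$ has exactly one
object of dimension~$c$, and this object is simple.
\end{proposition}

\begin{proof}
We use induction on $\dep(\gamma)$. If $\gamma$ is simple, then $c=e_i$
and $\lambda_i=0$, so the object is~$L_i$. Otherwise, let $s$ lower the
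depth of~$\gamma$. Then $\gamma$ is between the positive roots $s\gamma$
and~$\alpha_s$. Since $\gamma\in\Delta(P)$, this forces
$\alpha_s\notin P$. By \eqref{eq:Delta}, the induction hypothesis
applies to $sx$ and~$\sigma_sc$, and Lemma~\ref{lem:functors}(2)
completes the proof.
\end{proof}

\section{Rescaling. Bricks}
\label{sec:rescaling}

Reduction modulo $\varpi$ will be our way of letting the parameter tend
to zero. The category $\cA=\Rep_x(k)$ does not depend on~$x$, since all
$\lambda_i$ vanish in~$k$. Thus the categories attached to different
flats have a common limit, in which they can be compared.

A nonzero object of $\cA$ is a \emph{brick} if all of its nonzero
endomorphisms are invertible. The construction of bricks by successive
reflections, which appears in the next proof, is used by Dana, Speyer,
and Thomas~\cite{DST}.

\begin{lemma}
\label{lem:lift}
Let $c$ lie over $\gamma\in\Phi^+$. Then there exist bricks of
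dimension~$c$. Moreover, let $x$ be a parameter for a flat $P$
containing~$\gamma$. Then every brick $M$ of dimension $c$ is the
reduction of an object $\widehat M\in\Rep_x(\cO)$ such that each
composition factor of $\widehat M\otimes K$ has its dimension over a root
in~$\Delta(P)$.
\end{lemma}

\begin{proof}
A brick other than $L_i$ cannot have $L_i$ both as a quotient and as a
subobject. In other words, $q_i$ is surjective or $p_i$ is injective. So
if a brick is not one of the $L_i$ with $i\in I_s$, then some
$\Sigma_s^\eta$ is defined on it, and takes it to a brick.

We now use induction on $\dep(\gamma)$. If $\gamma$ is simple, then
$M=L_i$, and we take for $\widehat M$ a copy of $\cO$ at the vertex~$i$.
Otherwise, let $s$ lower the depth of~$\gamma$. Reflecting a brick of
dimension $\sigma_sc$ produces a brick of dimension~$c$.

Given any brick $M$ of dimension~$c$, choose $\eta$ so that
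$M'=\Sigma_s^\eta M$ is defined. Let $\widehat M'\in\Rep_{sx}(\cO)$ be a
lift of $M'$ provided by the induction hypothesis for the flat~$sP$. By
Nakayama's lemma, $\widehat M=\Sigma_s^{-\eta}\widehat M'$ is defined,
and it reduces to~$M$. If $\alpha_s\notin P$, the claim about
composition factors follows from Lemma~\ref{lem:functors}(2)
and~\eqref{eq:Delta}. If $\alpha_s\in P$, then $sP=P$ and
$\alpha_s\in\Delta(P)$, and it follows from Lemma~\ref{lem:functors}(3).
\end{proof}

\begin{proposition}
\label{pro:hom}
\textbf{1.}
If $M$ and $N$ are bricks of the same dimension $c\in\tPhi^+$, then
$\Hom(M,N)\neq0$.
\smallskip

\noindent\textbf{2.}
Let $P$ be a flat, and let $N$ be a brick whose dimension lies over a
root in $\Phi^+\cap P$. Then there are vectors $c'$ and~$c''$, each over
a root in $\Delta(P)$, such that $\Hom(M,N)\neq0$ for all bricks $M$ of
dimension~$c'$, and $\Hom(N,M)\neq0$ for all bricks $M$ of
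dimension~$c''$.
\end{proposition}

\begin{proof}
We begin with part~2. Choose a parameter for~$P$, and lift $N$ by
Lemma~\ref{lem:lift}. Let $c'$ be the dimension of a simple subobject of
$\widehat N\otimes K$. Lift a brick $M$ of dimension $c'$ using the same
parameter. By Proposition~\ref{pro:unique}, $\widehat M\otimes K$ is
isomorphic to that subobject. So there is a nonzero morphism
$\widehat M\otimes K\to\widehat N\otimes K$. Rescale it by a power of
$\varpi$ so that it maps $\widehat M$ into~$\widehat N$, but not
into~$\varpi\widehat N$. Its reduction is a nonzero morphism $M\to N$.
For~$c''$, use a simple quotient instead.

For part~1, let $P$ be the line through~$\rho(c)$. Then
$\widehat N\otimes K$ is simple by Proposition~\ref{pro:unique}, so
$c'=c$.
\end{proof}

Let us recall some elementary facts. A \emph{torsion class} is a
nonempty class $\cT\subseteq\cA$ closed under quotients and extensions.
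For any class~$\cX$, put
\[
\cX^\perp=\{M:\Hom(\cX,M)=0\},\qquad
{}^\perp\cX=\{M:\Hom(M,\cX)=0\}.
\]
The class ${}^\perp\cX$ is a torsion class. The class $\cX^\perp$ is
closed under subobjects and extensions, and does not change if $\cX$ is
replaced by the torsion class it generates. If $\cT$ is a torsion class,
then every $M$ has a unique subobject $A\in\cT$, its \emph{torsion
part}, such that $M/A\in\cT^\perp$. Hence $\cT={}^\perp(\cT^\perp)$.
The smallest torsion class $\cT_1\vee\cT_2$ containing two given ones
consists of the objects that have a filtration with each factor in
$\cT_1$ or~$\cT_2$.

For torsion classes $\cT_1\subseteq\cT_2$, let
\[
\cH(\cT_1,\cT_2)=\cT_1^\perp\cap\cT_2\,.
\]
This class is closed under extensions, and contains the image of any
morphism between two of its objects.

\begin{proposition}
\label{pro:brick}
Let $0=\cT_0\subseteq\cT_1\subseteq\cdots\subseteq\cT_r=\cA$ be torsion
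classes, and let $c\in\tPhi^+$. Then one of the classes
$\cH(\cT_{j-1},\cT_j)$ contains a brick of dimension~$c$.
\end{proposition}

To prove this, fix a parameter $x$ for the line through~$\rho(c)$, and
let $Z\in\Rep_x(K)$ be the simple object of dimension~$c$. A
\emph{lattice} in $Z$ is a subobject $\Lambda\in\Rep_x(\cO)$ that
spans~$Z$, and $\Lambda/\varpi\Lambda\in\cA$ will be called a
\emph{limit} of~$Z$. Lattices exist by Lemma~\ref{lem:lift}. Choosing
one corresponds to rescaling the basis vectors before taking the limit,
as in \cite[Section~4]{BFP}. We improve the choice by elementary
modifications, in the manner of Langton~\cite{La} and Ribet~\cite{Ri}.

\begin{lemma}
\label{lem:langton}
Let $\cT'\subseteq\cT\subseteq\cT''$ be torsion classes. If
$\cH(\cT',\cT'')$ contains a limit of~$Z$, then so does $\cH(\cT',\cT)$
or $\cH(\cT,\cT'')$.
\end{lemma}

\begin{proof}
Start with a lattice $\Lambda_0$ whose limit lies in $\cH(\cT',\cT'')$.
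Suppose that $\Lambda_n$ has been constructed, and that
$M_n=\Lambda_n/\varpi\Lambda_n$ lies in this class. Let $A_n$ be the
torsion part of $M_n$ for~$\cT$, and let $C_n=M_n/A_n$. Then
\[
A_n\in\cH(\cT',\cT),\qquad C_n\in\cH(\cT,\cT'').
\]
Let $\Lambda_{n+1}$ be the preimage of $A_n$ in~$\Lambda_n$. Its limit
$M_{n+1}$ has the subobject
$\varpi\Lambda_n/\varpi\Lambda_{n+1}\cong C_n$, with quotient~$A_n$.
So $M_{n+1}\in\cH(\cT',\cT'')$, and the process continues.

If some $C_n$ is zero, then $M_n\in\cH(\cT',\cT)$. Otherwise the
lattices decrease strictly, so their intersection does not span~$Z$.
Since $Z$ is simple, the intersection is zero. The compact sets
$\Lambda_n\setminus\varpi\Lambda_0$ thus have empty intersection, and
$\Lambda_n\subseteq\varpi\Lambda_0$ for some~$n$. Then
\[
M_n\cong\varpi^{-1}\Lambda_n/\Lambda_n\subseteq\Lambda_0/\Lambda_n\,.
\]
The right-hand side has a filtration with factors $C_0,\dots,C_{n-1}$.
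Hence $M_n$ has a filtration whose factors are subobjects of these.
Therefore $M_n\in\cT^\perp$, and so $M_n\in\cH(\cT,\cT'')$.
\end{proof}

The remaining argument is close to the one that labels covering
relations of torsion classes by bricks~\cite{DIRRT}.

\begin{proof}[Proof of Proposition~\ref{pro:brick}]
By Lemma~\ref{lem:langton}, some $\cH(\cT_{j-1},\cT_j)$ contains a limit
of~$Z$. Call an object of $\cA$ \emph{small} if its total dimension is
at most that of~$Z$. Since $k$ is finite, there are finitely many small
objects up to isomorphism. Choose torsion classes
$\cT_{j-1}\subseteq\cT'\subseteq\cT''\subseteq\cT_j$ so that
$\cH=\cH(\cT',\cT'')$ contains a limit of~$Z$ and, subject to this, has
as few small objects as possible. Let $N$ be a nonzero object of $\cH$
of least total dimension. Every nonzero morphism from an object of $\cH$
to $N$ is surjective, because its image lies in~$\cH$. In particular,
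$N$ is a brick.

We claim that every nonzero small $X\in\cH$ satisfies
\begin{equation}
\label{eq:both}
\Hom(N,X)\neq0,\qquad\Hom(X,N)\neq0.
\end{equation}
First let $\cT$ be the torsion class generated by $\cT'$ and~$N$. The
class $\cH(\cT,\cT'')=\cH\cap N^\perp$ omits~$N$. By minimality, it
contains no limit of~$Z$. By Lemma~\ref{lem:langton}, $\cH(\cT',\cT)$
contains a limit, and so it contains all small objects of~$\cH$. Thus
$X\in\cT$, whence $X\notin\cH\cap N^\perp$. Next let
$\cT=\cT''\cap{}^\perp N$. This time
$\cH(\cT',\cT)=\cH\cap{}^\perp N$ omits~$N$. The same reasoning gives
$X\in\cT^\perp$, whence $X\notin{}^\perp N$. This
proves~\eqref{eq:both}.

Take a surjection $X\to N$ with kernel~$X'$, and let $A$ be the torsion
part of $X'$ for~$\cT''$. We have an exact sequence
\[
0\to X'/A\to X/A\to N\to0 .
\]
Its outer terms lie in $(\cT')^\perp$, and its middle term lies
in~$\cT''$. So $X/A\in\cH$, and by \eqref{eq:both} there is a nonzero
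morphism $N\to X/A$. It does not factor through $X'/A\in(\cT'')^\perp$.
As $N$ is a brick, the sequence splits. Then $X'/A$ lies both in $\cT''$
and in $(\cT'')^\perp$, so it is zero. Thus $X'\in\cT''$, and therefore
$X'\in\cH$.

By induction, the dimension of every small object of $\cH$ is a multiple
of the dimension of~$N$. This applies to a limit of~$Z$. Since $c$ is
indivisible, $N$ has dimension~$c$.
\end{proof}

\section{Motivation and proof}
\label{sec:proof}

We will realize every biclosed set by a torsion class, and then add
roots to it by enlarging that class. For finite simply laced groups, the
link between the weak order and torsion classes of preprojective
algebras is due to Mizuno~\cite{Mi}. The idea of approaching infinite
biclosed sets in this way appears in~\cite{DST}, and in Barkley's work
on the affine symmetric group~\cite{Ba}.

\subsection{Example: a single edge}
Let $W$ be of type~$A_2$. Our graph then consists of two disjoint edges;
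consider one of them. A representation of dimension $(1,1)$ is a pair of
scalars with $qp=\lambda$. For $\lambda\neq0$, any two such pairs differ
by rescaling. The choices $(p,q)=(1,\lambda)$ and $(\lambda,1)$ tend to
two different bricks as $\lambda\to0$. Each is an extension of the two
simple objects, and they are taken in opposite orders. A torsion class
which contains both simple objects contains both bricks, and a torsion
class which contains neither simple object contains neither brick. So
the dimensions of the bricks in a torsion class form a biclosed set,
that is, one of the solutions in Remark~\ref{rem:ybe}.

In general, for a torsion class $\cT$ we put
\begin{align*}
\tB(\cT)&=\{c\in\tPhi^+:\ \cT\text{ contains a brick of dimension }c\},\\
B(\cT)&=\{\gamma\in\Phi^+:\ \text{some vector over $\gamma$ lies in }
\tB(\cT)\}.
\end{align*}
Propositions \ref{pro:hom}(1) and~\ref{pro:brick} show that, for
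$c\in\tPhi^+$,
\begin{equation}
\label{eq:dichotomy}
c\notin\tB(\cT)\iff\cT^\perp\text{ contains a brick of dimension }c.
\end{equation}

\subsection{Reflections of torsion classes}
For $s\in S$, let $\cL_s$ be the torsion class of all direct sums of the
$L_i$ with $i\in I_s$. Put $\cU_s={}^\perp\cL_s$ and
$\cV_s=\cL_s^\perp$. These are the domains in $\cA$ of $\Sigma_s^+$
and~$\Sigma_s^-$, respectively. Replacing $M_i$ by the image of $q_i$ for
$i\in I_s$ gives a subobject of $M$ in~$\cU_s$, with quotient in~$\cL_s$.
Hence $\cU_s^\perp=\cL_s$. A torsion class is contained in $\cU_s$ if it
contains none of the $L_i$ with $i\in I_s$, and it contains $\cL_s$ if it
contains all of them.

\begin{lemma}
\label{lem:mutation}
There are mutually inverse, inclusion-preserving bijections between the
torsion classes contained in $\cU_s$ and those containing~$\cL_s$, both
denoted by $\cT\mapsto s\cdot\cT$, with the following property. If
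$c\in\tPhi^+$ does not lie over~$\alpha_s$, then
\begin{equation}
\label{eq:equivariant}
c\in\tB(\cT)\iff\sigma_sc\in\tB(s\cdot\cT).
\end{equation}
Consequently, $B(s\cdot\cT)=s\cdot B(\cT)$. Each of the two bijections
preserves~$\vee$.
\end{lemma}

\begin{proof}
By a \emph{splitting} of $\cU_s$ we mean a pair $(\cX,\cY)$ of its
subclasses, closed under isomorphism, such that $\Hom(\cX,\cY)=0$ and
every object of $\cU_s$ has a subobject in $\cX$ with quotient in~$\cY$.
These conditions imply that $\cX=\cU_s\cap{}^\perp\cY$, which is a
torsion class, and that $\cY=\cU_s\cap\cX^\perp$. So the splittings of
$\cU_s$ are exactly the pairs $(\cT,\ \cU_s\cap\cT^\perp)$ for torsion
classes $\cT\subseteq\cU_s$. Dually, the splittings of $\cV_s$ are the
pairs $(\cV_s\cap\cT,\ \cT^\perp)$ for torsion classes
$\cT\supseteq\cL_s$.

By Lemma~\ref{lem:functors}(1), the functors $\Sigma_s^\pm$ carry
splittings to splittings. This defines the bijections. They preserve
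inclusions, and hence $\vee$, because both families of torsion classes
are closed under~$\vee$.

It suffices to prove \eqref{eq:equivariant} for $\cT\subseteq\cU_s$.
Apply Proposition~\ref{pro:brick} to the chain
$0\subseteq\cT\subseteq\cU_s\subseteq\cA$. The class
$\cH(\cU_s,\cA)=\cL_s$ has no object of dimension~$c$. So there is a
brick of dimension $c$ in~$\cT$ or in $\cU_s\cap\cT^\perp$. Its image
under $\Sigma_s^+$ is a brick of dimension $\sigma_sc$ in $s\cdot\cT$ or
in $(s\cdot\cT)^\perp$, respectively. Now use~\eqref{eq:dichotomy}.
\end{proof}

The next lemma is the source of biclosed sets that differ in a single
root.

\begin{lemma}
\label{lem:symmetric}
Let $\cT\subseteq\cU_s$ and $\cT^+=\cT\vee\cL_s$. Then
\[
\tB(s\cdot\cT^+)=\tB(\cT^+)\setminus\{e_i:i\in I_s\},
\]
and this set is stable under~$\sigma_s$.
\end{lemma}

\begin{proof}
Let $N\in\cT^+$. Choose a filtration of $N$ in which each factor lies in
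$\cT$ or is a simple object of~$\cL_s$. Let $f:N\to L_i$ be nonzero,
with $i\in I_s$, and consider the first step of the filtration on which
$f$ does not vanish. The corresponding factor maps onto~$L_i$, so it is
not in~$\cT$, and must be~$L_i$. Intersecting the filtration with
$\ker f$ removes this factor and preserves the others. Thus
$\ker f\in\cT^+$. By iteration, any subobject of $N$ with quotient in
$\cL_s$ lies in~$\cT^+$.

Now let $M\in s\cdot\cT^+$, so that $N=\Sigma_s^+M\in\cT^+$. By what was
just shown, the image of the morphism $M\to N$ of
Lemma~\ref{lem:functors}(3) lies in~$\cT^+$. Its kernel lies in~$\cL_s$.
Hence $M\in\cT^+$, and we have proved that $s\cdot\cT^+\subseteq\cT^+$.

Let $D=\tB(\cT^+)\setminus\{e_i:i\in I_s\}$. By \eqref{eq:equivariant},
$\sigma_sD=\tB(s\cdot\cT^+)\subseteq D$. Equality holds because
$\sigma_s$ is an involution.
\end{proof}

\subsection{Balanced classes}
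To return from the graph to the group~$W$, we need torsion classes that
treat all vectors over a root in the same way.

\begin{definition}
A torsion class $\cT$ is \emph{balanced at} $\gamma\in\Phi^+$ if
$\tB(\cT)$ contains either all or none of the vectors over~$\gamma$. It
is \emph{$d$-balanced} if it is balanced at every root in~$\Phi_d$, and
\emph{balanced} if it is $d$-balanced for all~$d$.
\end{definition}

For example, $\cL_s$ is balanced, and $B(\cL_s)=\{\alpha_s\}$. If $\cT$
is $d$-balanced with $d\geq1$, then $s\cdot\cT$ is defined for every
$s\in S$, and is $(d-1)$-balanced by~\eqref{eq:equivariant}.

\begin{proposition}
\label{pro:biclosed}
If $\cT$ is balanced, then $B(\cT)$ is biclosed.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mutation}, every set $w\cdot B(\cT)$ comes from a
balanced class. So it is enough to check the condition of
Lemma~\ref{lem:test} for $w=1$. Let $P$ be a two-dimensional flat, and
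let $\gamma\in\Phi^+\cap P$.

Suppose that $\Delta(P)\subseteq B(\cT)$ and $\gamma\notin B(\cT)$. By
\eqref{eq:dichotomy}, there is a brick $N\in\cT^\perp$ whose dimension
lies over~$\gamma$. Let $c'$ be as in Proposition~\ref{pro:hom}(2).
Since $\cT$ is balanced, it contains a brick $M$ of dimension~$c'$. Then
$\Hom(M,N)\neq0$, a contradiction.

Suppose that $\Delta(P)$ is disjoint from $B(\cT)$ and
$\gamma\in B(\cT)$. Take a brick $N\in\cT$ whose dimension lies
over~$\gamma$, and then a brick $M\in\cT^\perp$ of dimension~$c''$.
Again $\Hom(N,M)\neq0$ is a contradiction.
\end{proof}

\begin{proposition}
\label{pro:join}
Let $d\geq1$, let $\cT_1$ and $\cT_2$ be $d$-balanced, and let
$\cT=\cT_1\vee\cT_2$.
\smallskip

\noindent\textbf{1.}
The class $\cT$ is $d$-balanced.
\smallskip

\noindent\textbf{2.}
If a biclosed set $B$ contains $B(\cT_j)\cap\Phi_d$ for $j=1,2$, then it
contains $B(\cT)\cap\Phi_d$.
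\end{proposition}

\begin{proof}
A simple object lies in $\cT$ only if it lies in $\cT_1$ or~$\cT_2$.
This settles the case $d=1$. Let $d>1$, and assume both parts for $d-1$.
It remains to consider a root $\gamma$ of depth~$d$. Choose $s$ with
$\dep(s\gamma)=d-1$, and put $\cT_j^+=\cT_j\vee\cL_s$. We claim that
\begin{equation}
\label{eq:claim}
\begin{array}{l}
s\cdot\cT_j^+\text{ is $(d-1)$-balanced};\\[.05in]
B(s\cdot\cT_j^+)\cap\Phi_{d-1}\subseteq s\cdot B
\quad\text{if }\alpha_s\in B.
\end{array}
\end{equation}

If $\cT_j\supseteq\cL_s$, this follows from Lemma~\ref{lem:mutation},
since $s$ changes depth by at most~$1$. Otherwise $\cT_j\subseteq\cU_s$.
By the induction hypothesis for $\cT_j$ and~$\cL_s$, the class $\cT_j^+$
is $(d-1)$-balanced. By Lemma~\ref{lem:symmetric}, so is $s\cdot\cT_j^+$.
Suppose that $\alpha_s\in B$. The induction hypothesis also gives
$B(\cT_j^+)\cap\Phi_{d-1}\subseteq B$. Let
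$\beta\in B(s\cdot\cT_j^+)\cap\Phi_{d-1}$. By Lemma~\ref{lem:symmetric},
both $\beta$ and $s\beta$ lie in $B(\cT_j^+)$. In particular,
$\beta\in B$. If $\dep(s\beta)\leq d-1$, then $s\beta\in B$ as well. If
not, then $(\beta,\alpha_s)<0$, so $s\beta$ is between $\beta$
and~$\alpha_s$, and lies in $B$ because $B$ is closed. In both cases
$\beta\in s\cdot B$, which proves~\eqref{eq:claim}.

Let $\cT^+=\cT_1^+\vee\cT_2^+\supseteq\cT$. Apply the induction
hypothesis to
\[
s\cdot\cT^+=(s\cdot\cT_1^+)\vee(s\cdot\cT_2^+)
\]
at the root~$s\gamma$, and go back by~\eqref{eq:equivariant}. We find
that $\cT^+$ is balanced at~$\gamma$. If $\alpha_s\in B$, we also find
that $\gamma\in B(\cT^+)$ implies $\gamma\in B$. This proves part~1 when
$\cT\supseteq\cL_s$, and part~2 when $\alpha_s\in B$.

In the remaining case of either part, both $\cT_1$ and $\cT_2$ are
contained in~$\cU_s$. Then
$s\cdot\cT=(s\cdot\cT_1)\vee(s\cdot\cT_2)$, and the classes
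$s\cdot\cT_j$ are $(d-1)$-balanced. If $\alpha_s\notin B$, then
\eqref{eq:action} gives
$B(s\cdot\cT_j)\cap\Phi_{d-1}\subseteq s\cdot B$. We conclude as before,
by the induction hypothesis at~$s\gamma$.
\end{proof}

\begin{lemma}
\label{lem:step}
Let $\cT$ be balanced, and let $B'$ be a biclosed set with
$B(\cT)\subsetneq B'$. Then there are a balanced class
$\cT'\supseteq\cT$ and a root $\gamma\in B(\cT')\setminus B(\cT)$ such
that $B(\cT')\subseteq B'$ and $B(\cT')\setminus\{\gamma\}$ is biclosed.
\end{lemma}

\begin{proof}
We use induction on the least depth of a root in $B'\setminus B(\cT)$.
Suppose first that this set contains a simple root~$\alpha_s$. Take
$\cT'=\cT\vee\cL_s$ and $\gamma=\alpha_s$. By
Proposition~\ref{pro:join}, $\cT'$ is balanced and $B(\cT')\subseteq B'$.
By Lemma~\ref{lem:symmetric},
$B(\cT')\setminus\{\alpha_s\}=B(s\cdot\cT')$, which is biclosed by
Proposition~\ref{pro:biclosed}.

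Otherwise, let $s$ lower the depth of a root of least depth in
$B'\setminus B(\cT)$. The root $\alpha_s$ lies in both of $B(\cT)$
and~$B'$, or in neither. By \eqref{eq:action}, the action of $s$
preserves inclusions among the sets lying between these two, and
transforms their differences by~$s$. So the induction hypothesis applies
to $s\cdot\cT$ and $s\cdot B'$. Let $\cT''$ and $\gamma''$ be the class
and the root it provides. Since
\[
B(s\cdot\cT)\subseteq B(\cT'')\subseteq s\cdot B',
\]
the classes $s\cdot\cT$ and $\cT''$ both contain~$\cL_s$ or are both
contained in~$\cU_s$. By Lemma~\ref{lem:mutation}, $\cT'=s\cdot\cT''$
and $\gamma=s\gamma''$ have the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
We first show that every biclosed set $B$ comes from a balanced class.
Consider the balanced classes $\cT$ with $B(\cT)\subseteq B$. The zero
class is one of them, and the union of a chain of such classes is
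another. By Zorn's lemma, there is a maximal one. By
Lemma~\ref{lem:step}, it satisfies $B(\cT)=B$.

Lemma~\ref{lem:step} and Proposition~\ref{pro:biclosed} now give the
following. For any biclosed sets $B\subsetneq B'$, there are biclosed
sets $C$ and $C'$ with
\begin{equation}
\label{eq:jump}
B\subseteq C\subseteq C'\subseteq B',\qquad|C'\setminus C|=1.
\end{equation}

To prove part~1, extend the given chain to a maximal chain
$\mathcal{C}$ of biclosed sets. The union and the intersection of any
subfamily of $\mathcal{C}$ are biclosed and comparable with all members
of~$\mathcal{C}$, so they belong to~$\mathcal{C}$. For
$\gamma\in\Phi^+$, let $B_\gamma^-$ be the largest member of
$\mathcal{C}$ that omits~$\gamma$, and let $B_\gamma^+$ be the smallest
member that contains it. By maximality, no biclosed set lies strictly
between them. Hence \eqref{eq:jump} gives
$B_\gamma^+\setminus B_\gamma^-=\{\gamma\}$.

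Thus $\mathcal{C}$ separates any two positive roots. Declaring
$\beta<\gamma$ if $\beta\in B_\gamma^-$ defines a total order, and all
members of $\mathcal{C}$ are initial sections of it. Let $\alpha<\beta$,
and let $\gamma$ be between them. The closed sets $B_\beta^+$ and
$\Phi^+\setminus B_\alpha^-$ both contain $\alpha$ and~$\beta$, so they
contain~$\gamma$. This means that $\alpha<\gamma<\beta$, and part~1 is
proved for finite~$S$.

Now let $S$ be arbitrary. For each finite $J\subseteq S$, intersect the
given chain with the root system of the parabolic subgroup~$W_J$, and
choose an ordering for $W_J$ as above. Each condition on the desired
order involves at most three roots, and any finite set of roots belongs
to some~$W_J$. By compactness of the space of binary relations
on~$\Phi^+$, all the conditions can be met simultaneously.

The initial sections of a total order determine it, and they form a
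maximal chain among all subsets. So part~2 follows from part~1. For
part~3, apply part~1 to the chain $B\subset B'$. If $B'\setminus B$
contained two roots $\beta<\gamma$, then the initial section ending at
$\beta$ would lie strictly between $B$ and~$B'$.
\qed

\section{Twisted Bruhat orders}
\label{sec:twisted}

The \emph{Bruhat graph} of $W$ has an edge from $w$ to $s_\gamma w$
whenever $\gamma\in\Phi^+$ and $s_\gamma w$ is longer than~$w$. For
$B\subseteq\Phi^+$, let $\Omega_B$ be the digraph obtained by reversing
all edges with $\gamma\in B$. When $B$ is an initial section of a
reflection ordering, Dyer~\cite{Dy92} showed that $\Omega_B$ is acyclic,
and studied the resulting \emph{twisted Bruhat order}, including
shellings of its intervals. Edgar~\cite{Ed} later proved that $\Omega_B$
is acyclic if and only if $B$ is biclosed. Together with
Theorem~\ref{th:main}, this shows that Dyer's construction already
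accounts for all orders of this kind.

\begin{corollary}
\label{cor:twisted}
For any Coxeter system and any $B\subseteq\Phi^+$, the digraph
$\Omega_B$ is acyclic if and only if $B$ is an initial section of a
reflection ordering.
\end{corollary}

In a finite Coxeter group, one can pass from any biclosed set to any
other through biclosed sets, changing the roots of their symmetric
difference one at a time. Theorem~\ref{th:main} extends this to nested
pairs in an arbitrary group. The hypothesis that the sets are nested
cannot be dropped. The sets in the following example are among those
described in~\cite{BS1}.

\begin{example}
\label{ex:affine}
Let $W$ be of type $\widetilde A_3$. Its roots are
$\epsilon_i-\epsilon_j+n\delta$, where $i\neq j$ lie in $\{1,2,3,4\}$
and $n\in\mathbb{Z}$. Let $H_0$ consist of the positive roots with
$\{i,j\}=\{1,2\}$ and the negative roots with $\{i,j\}=\{3,4\}$. Both
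parts are closed, and there is no root between an element of one part
and an element of the other. So $H_0$ is closed. Let $D$ be the set of
roots with $i\leq2<j$. The sum of the coefficients of $\epsilon_1$ and
$\epsilon_2$ is zero on $H_0$ and positive on~$D$. Hence $H_0\cup D$ and
$H_0\cup(-D)$ are closed, and they equal $H(B_+)$ and $H(B_-)$ for two
biclosed sets $B_+$ and~$B_-$ with infinite symmetric difference.
Neither is cut out by a half-space, since $H_0$ contains the four roots
\[
\epsilon_1-\epsilon_2,\qquad\epsilon_2-\epsilon_1+\delta,\qquad
\epsilon_4-\epsilon_3,\qquad\epsilon_3-\epsilon_4-\delta,
\]
whose sum is zero.

Let $B$ be biclosed, with $B_+\cap B_-\subseteq B\subseteq B_+\cup B_-$.
Then $H(B)\supseteq H_0$. Starting from a root of~$D$ and staying
in~$D$, we can change $i$ by adding one of the first two roots above,
and change $j$ by adding one of the last two. Two steps of the first
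kind add~$\delta$, and two steps of the second kind subtract it. So any
root of $D$ can be reached from any other, and the closed set $H(B)$
contains either all of $D$ or none of it. Therefore $B=B_+$ or $B=B_-$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ba}
G.~T.~Barkley, Extended weak order for the affine symmetric group,
preprint, 2025.

\bibitem{rank3}
G.~Barkley, C.~Defant, P.~Hersh, J.~McCammond, T.~McConville, and
D.~E.~Speyer, Extended weak order in all rank three Coxeter groups,
arXiv:2610.38849.

\bibitem{BS1}
G.~T.~Barkley and D.~E.~Speyer, Combinatorial descriptions of biclosed
sets in affine type, \textsl{Combinatorial Theory} \textbf{4} (2024),
no.~2, Paper~7.

\bibitem{BS2}
G.~T.~Barkley and D.~E.~Speyer, Affine extended weak order is a lattice,
preprint, 2023.

\bibitem{BK}
P.~Baumann and J.~Kamnitzer, Preprojective algebras and MV polytopes,
\textsl{Represent.\ Theory} \textbf{16} (2012), 152--188.

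\bibitem{BB}
A.~Bj\"orner and F.~Brenti, \textsl{Combinatorics of Coxeter groups},
Springer, 2005.

\bibitem{BFP}
F.~Brenti, S.~Fomin, and A.~Postnikov, Mixed Bruhat operators and
Yang-Baxter equations for Weyl groups, \textsl{Internat.\ Math.\ Res.\
Notices} (1999), no.~8, 419--441.

\bibitem{CBH}
W.~Crawley-Boevey and M.~P.~Holland, Noncommutative deformations of
Kleinian singularities, \textsl{Duke Math.~J.} \textbf{92} (1998),
605--635.

\bibitem{DST}
W.~Dana, D.~E.~Speyer, and H.~Thomas, Shard modules of preprojective
algebras, preprint, 2023.

\bibitem{DIRRT}
L.~Demonet, O.~Iyama, N.~Reading, I.~Reiten, and H.~Thomas, Lattice
theory of torsion classes: beyond $\tau$-tilting theory, \textsl{Trans.\
Amer.\ Math.\ Soc.\ Ser.~B} \textbf{10} (2023), 542--612.

\bibitem{Dy90}
M.~J.~Dyer, Reflection subgroups of Coxeter systems, \textsl{J.~Algebra}
\textbf{135} (1990), 57--73.

\bibitem{Dy91}
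M.~J.~Dyer, On the ``Bruhat graph'' of a Coxeter system,
\textsl{Compositio Math.} \textbf{78} (1991), 185--191.

\bibitem{Dy93}
M.~J.~Dyer, Hecke algebras and shellings of Bruhat intervals,
\textsl{Compositio Math.} \textbf{89} (1993), 91--115.

\bibitem{Dy92}
M.~J.~Dyer, Hecke algebras and shellings of Bruhat intervals~II. Twisted
Bruhat orders, \textsl{Contemp.\ Math.} \textbf{139} (1992), 141--165.

\bibitem{Dy19}
M.~J.~Dyer, On the weak order of Coxeter groups, \textsl{Canad.~J.\
Math.} \textbf{71} (2019), 299--336.

\bibitem{Ed}
T.~Edgar, Sets of reflections defining twisted Bruhat orders,
\textsl{J.~Algebraic Combin.} \textbf{26} (2007), 357--362.

\bibitem{Kac}
V.~G.~Kac, \textsl{Infinite dimensional Lie algebras}, 3rd ed.,
Cambridge University Press, 1990.

\bibitem{La}
S.~G.~Langton, Valuative criteria for families of vector bundles on
algebraic varieties, \textsl{Ann.\ of Math.} \textbf{101} (1975),
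88--110.

\bibitem{Lu}
G.~Lusztig, Some examples of square integrable representations of
semisimple $p$-adic groups, \textsl{Trans.\ Amer.\ Math.\ Soc.}
\textbf{277} (1983), 623--653.

\bibitem{Mi}
Y.~Mizuno, Classifying $\tau$-tilting modules over preprojective
algebras of Dynkin type, \textsl{Math.~Z.} \textbf{277} (2014),
665--690.

\bibitem{Ri}
K.~A.~Ribet, A modular construction of unramified $p$-extensions of
$\mathbb{Q}(\mu_p)$, \textsl{Invent.\ Math.} \textbf{34} (1976),
151--162.

\end{thebibliography}

\end{document}
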